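\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{\sffamily\bfseries Nilpotent extensions with prescribed ramified primes\\ and non-abelian genus theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a non-trivial finite nilpotent group. We prove that \emph{every} sufficiently large finite set of primes congruent to $1$ modulo the exponent of $G$ is the set of ramified primes of a $G$-extension of $\Q$. If $\#G > 2$, the number of such extensions is exponential in the size of the set. Nothing is assumed about the residue symbols among the primes. We also prove an existence theorem over arbitrary number fields.

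As a consequence we extend the lower bound of genus theory to non-abelian groups. For instance, each finite $2$-group generated by involutions is the Galois group of an unramified extension of every quadratic field with sufficiently many ramified primes.
\end{abstract}

\section{Introduction}
Fix a finite nilpotent group $G \neq 1$. For a finite set $S$ of prime numbers we study
\[
N(S, G) := \#\{L/\Q \text{ Galois} : \Gal(L/\Q) \cong G, \ \{q \text{ prime} : q \mid \Delta(L/\Q)\} = S\}.
\]
Malle's conjecture \cite{Malle1, Malle2} and its refinements \cite{LS} are statements about averages of quantities of this kind. Here we ask what happens for an individual $S$.

Koymans and Pagano \cite{KP} parametrize $G$-extensions by distributing the ramified primes among the elements of $G$. A distribution comes from a field only if a series of central embedding problems can be solved, and this depends on the Frobenius elements at the ramified primes. They prove Malle's conjecture when the non-trivial elements of least order are central, and they derive it heuristically in general by treating these Frobenius elements as random.

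For a single set $S$ there is no randomness to appeal to: already the power residue symbols among the primes of $S$ can be prescribed almost at will. Our first theorem shows that the embedding problems can be solved nevertheless.

\begin{theorem}
\label{tQ}
For every non-trivial finite nilpotent group $G$ there is an integer $R$ with the following property. Suppose that $G$ is generated by elements of order dividing $e$. Let $S$ be a finite set of primes, each congruent to $1$ modulo some prime divisor of $\#G$, and at least $R$ of them congruent to $1$ modulo $e$. \\
$(a)$ There is a Galois extension of $\Q$ with group $G$ whose set of ramified primes is exactly $S$ and whose ramification indices all divide $e$. \\
$(b)$ If $\#G > 2$ and all primes in $S$ are congruent to $1$ modulo the exponent of $G$, then
\[
2^{\#S/3} \ll_G N(S, G) \leq (\#G)^{\#S}.
\]
\end{theorem}

A prime $q \nmid \#G$ can ramify in a $G$-extension only if it is $1$ modulo a prime divisor of $\#G$, so the first condition on $S$ is forced for such primes. If $\#G$ is even, the theorem shows that almost every odd squarefree integer is the product of the ramified primes of a $G$-field. If $G$ is a $p$-group generated by elements of order $p$, it shows that $D^{(p - 1)\#G/p}$ is the absolute value of the discriminant of a $G$-field for every product $D$ of at least $R$ distinct primes congruent to $1$ modulo $p$.

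We deduce Theorem \ref{tQ} from the following result, which holds over any number field and controls the local behavior of the extension.

\begin{theorem}
\label{tMain}
Let $K$ be a number field, let $T$ be a finite set of places of $K$, and let $G$ be a finite nilpotent group generated by elements $g_1, \dots, g_d$ of order dividing $e$. There is an integer $R$, depending only on $\#G$, $[K : \Q]$, $\#T$ and the $p$-ranks of $\Cl(K)$ for $p \mid \#G$, such that the following holds.

Let $S$ be any set of at least $R$ primes $\q \notin T$ of $K$ with $N\q \equiv 1 \bmod e$. Then there is a Galois extension $M/K$ with group $G$ that is unramified outside $S$ and totally split at $T$ and at the archimedean places. At each ramified prime the decomposition group equals the inertia group and is conjugate to one of the groups $\langle g_j \rangle$.
\end{theorem}

Nilpotent groups were realized as Galois groups by Scholz \cite{Scholz}, Reichardt \cite{Reichardt} and Shafarevich \cite{Shafarevich}. In these constructions, and in later work on minimal ramification such as \cite{KS}, the ramified primes are selected by a density theorem so as to suit the fields built before. In Theorem \ref{tMain} the primes are given in advance.

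Which groups occur with given ramification is an old problem, see Harbater \cite{Harbater}. For $p$-groups one has Koch's presentation \cite{Koch} of the Galois group of the maximal pro-$p$ extension unramified outside $S$, and Fr\"ohlich's description \cite{Frohlich} of fields of class two by residue symbols. Boston and Ellenberg \cite{BE} conjecture how this group is distributed for random $S$. For large $S$ it satisfies the Golod--Shafarevich inequality \cite{GS}, so by Zelmanov's theorem \cite{Zelmanov} every finite $p$-group is a quotient of one of its \emph{subgroups}. Counting generators and relations cannot produce prescribed quotients of the group itself, as we show in Proposition \ref{pGeneric}.

Our main application concerns unramified extensions. By Gauss's genus theory, a quadratic field with many ramified primes has a class group of large $2$-rank. Roquette and Zassenhaus \cite{RZ} extended this to $p$-ranks in fields of bounded degree in which many primes become $p$-th powers. The next theorem is a non-abelian counterpart. Throughout, an unramified extension is also unramified at infinity.

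\begin{theorem}
\label{tGenus}
Let $K$ be a number field, let $n \geq 1$, and let $G$ be a finite nilpotent group generated by elements of order dividing $e$. There is an integer $R = R(K, n, G)$ such that the following holds. Suppose that $[L : K] \leq n$ and that at least $R$ primes $\q$ of $K$ with $N\q \equiv 1 \bmod e$ become $e$-th powers of ideals in $L$. Then $L$ has an unramified Galois extension with group $G$.

In particular, a finite $p$-group generated by elements of order $p$ is the Galois group of an unramified extension of every cyclic number field of degree $p$ with sufficiently many ramified primes.
\end{theorem}

Some hypothesis on the generators is needed, since by \cite{RR} there are quadratic fields with arbitrarily many ramified primes and no unramified $\Z/4\Z$-extension. Non-abelian unramified extensions of quadratic fields have been studied on average, for example by Wood \cite{Wood} and Alberts--Klys \cite{AK}. Theorem \ref{tGenus} applies to each field separately. For this reason it gives a statistical result in any nilpotent family, without an asymptotic formula for the size of the family.

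\begin{corollary}
\label{cDensity}
Let $H$ be a non-trivial finite nilpotent group, let $p$ be the least prime dividing $\#H$, and put $a := p/((p - 1)\#H)$. Let $G$ be a finite $p$-group generated by elements of order $p$. The number of Galois $H$-fields $L$ with $|\Delta(L/\Q)| \leq X$ and without an unramified $G$-extension is
\[
\ll_{G, H} \frac{X^{a} (\log \log X)^R}{\log X}
\]
for some $R = R(G, H)$. These fields have density zero among all $H$-fields.
\end{corollary}

Arbitrary $p$-groups appear once we allow ourselves to discard some of the primes.

\begin{corollary}
\label{cSubset}
Let $G$ be a finite $p$-group. Every sufficiently large set of primes congruent to $1$ modulo $p$ contains the set of ramified primes of a real cyclic field of degree $p$ that has an unramified $G$-extension.
\end{corollary}

These results have two limitations. First, they do not give Malle's asymptotic formula, and the base $2^{1/3}$ in Theorem \ref{tQ} is not meant to be sharp. For recent progress on asymptotic counts see \cite{AB, ALWW, Hansen, SV}. Second, our $R$ is a hypergraph Ramsey number, hence effective but enormous. Proposition \ref{pLower} shows that the true threshold can be quadratic in the number of generators of $G$, and we do not know its order of magnitude.

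Let us describe the proof. Each prime of $S$ imposes one relation, which involves its Frobenius element. We expand these elements as non-commutative power series in the inertia generators. The coefficients are the arithmetic Milnor numbers of Morishita \cite{Morishita}, which generalize Legendre and R\'edei symbols. We never compute them. By Ramsey's theorem there is a subset of $S$ on which they depend only on the relative order of their indices. We then give the same inertia generator to $\#G$ consecutive primes of this subset. The effect of such a block on any other prime is a sum of multiples of binomial coefficients, and these vanish modulo $p$.

Killing obstructions by mapping many generators to few goes back to Shafarevich's shrinking procedure, see \cite[\S 9.6]{NSW}. Shrinking removes a bounded number of obstructions, whereas here every prime brings its own. Ramsey-type arguments on sets of primes also occur, for a different purpose, in the work of Smith \cite{Smith}.

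Section \ref{sPrelim} recalls the presentation that we need, and Section \ref{sGroup} contains the key combinatorial step. The results above are proved in Section \ref{sProofs}. Section \ref{sLimits} gives the two negative results just mentioned.

\section{Preliminaries and setup}
\label{sPrelim}
We write $[k] := \{1, \dots, k\}$. Homomorphisms of profinite groups are continuous, and $\FF_p$ always carries the trivial action. For a number field $K$ we fix, for each place $v$, an embedding $G_{K_v} \to G_K$ of absolute Galois groups.

The material in this section is standard, see \cite[Chapter 11]{Koch} and \cite[Section 6]{KP}. We include proofs because we need bounds that are independent of $S$.

Let $K$ be a number field of degree $n$, let $p$ be a prime and put $\rho := \dim_{\FF_p} \Cl(K)[p]$. Let $T$ be a finite set of places, and let $S$ be a finite set of primes $\q \notin T$ with $N\q \equiv 1 \bmod p$. Put
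\[
V := \{a \in K^\ast : (a) \text{ is the } p\text{-th power of a fractional ideal}\}/K^{\ast p}.
\]
This is an extension of $\Cl(K)[p]$ by $\mathcal{O}_K^\ast/\mathcal{O}_K^{\ast p}$, so $\dim V \leq n + \rho$. An element of $K^\ast$ that is not a $p$-th power fails to be a $p$-th power in infinitely many completions. We can therefore choose a set of places $\Sigma_0$, disjoint from $S$, such that
\begin{itemize}
\item $\Sigma_0$ contains $T$, the archimedean places and the places above $p$;
\item the map $V \to \prod_{v \in \Sigma_0} K_v^\ast/K_v^{\ast p}$ is injective;
\item $\#\Sigma_0 \leq \#T + 3n + \rho$.
\end{itemize}
Put $\Sigma := \Sigma_0 \cup S$. Let $\cG$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $\Sigma$, which is a finitely generated pro-$p$ group. Let $\cG_v$ be the maximal pro-$p$ quotient of $G_{K_v}$.

\begin{lemma}
\label{lCFT}
$(a)$ Let characters $\chi_v \in H^1(G_{K_v}, \FF_p)$ be given for $v \notin \Sigma_0$, almost all of them unramified. Then there is $\chi \in H^1(G_K, \FF_p)$ that agrees with $\chi_v$ on inertia for every $v \notin \Sigma_0$. \\
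$(b)$ The map $H^2(\cG, \FF_p) \to \prod_{v \in \Sigma} H^2(\cG_v, \FF_p)$ is injective.
\end{lemma}

\begin{proof}
Let $J$ be the id\`ele group and let $U = \prod_v U_v$ be the group of unit id\`eles, with $U_v = K_v^\ast$ for archimedean $v$. An element of $V$ can be written as $uj^p$ with $u \in U$ and $j \in J$. This defines a map $V \to U/U^p$ whose image is the kernel of $U/U^p \to J/K^\ast J^p$.

By local class field theory the $\chi_v$ define a character of $\prod_{v \notin \Sigma_0} U_v/U_v^p$. Since $V$ injects into $\prod_{v \in \Sigma_0} U_v/U_v^p$, we can extend this to a character of $U/U^p$ that vanishes on $V$. The image of $U$ is an open subgroup of the $\FF_p$-vector space $J/K^\ast J^p$, so the character extends to that space. Global class field theory now gives $(a)$.

Let $\theta$ lie in the kernel of the map in $(b)$. It is inflated from a finite quotient $Q$ of $\cG$, where it defines a central extension $E$ of $Q$ by $\FF_p$. The map $G_{K_v} \to Q$ lifts to $E$ for $v \in \Sigma$ by assumption. For $v \notin \Sigma$ it is unramified, and so it has an unramified lift. The map
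\[
H^2(G_K, \FF_p) \to \prod_v H^2(G_{K_v}, \FF_p)
\]
is injective, as one sees by restricting to $K(\zeta_p)$ and applying the Hasse principle for the Brauer group. Hence there is a global lift $G_K \to E$.

At each $v \notin \Sigma$ this lift differs from an unramified lift by a character $\chi_v$. After twisting by a character from part $(a)$, it is unramified outside $\Sigma$. It then factors through $\cG$, so $\theta = 0$.
\end{proof}

The next proposition is the only arithmetic input for Theorem \ref{tMain}.

\begin{proposition}
\label{pPresentation}
Let $F_S$ be the free pro-$p$ group on symbols $x_\q$ for $\q \in S$. There are elements $y_\q \in F_S$ for $\q \in S$, and $w_1, \dots, w_u \in F_S$ with
\[
u \leq 7n + 2\rho + 2\#T,
\]
that have the following property. Let $\psi$ be a homomorphism from $F_S$ to a finite $p$-group $P$ such that
\begin{align}
\label{eRelations}
\psi(y_\q x_\q y_\q^{-1}) = \psi(x_\q)^{N\q} \ \text{ for } \q \in S, \qquad \psi(w_l) = 1 \ \text{ for } l \in [u].
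\end{align}
Then there is a homomorphism $\varphi: G_K \to P$ that is unramified outside $S$ and trivial on $G_{K_v}$ for all $v \in T$ and all archimedean $v$. For $\q \in S$ it maps the inertia group onto $\langle \psi(x_\q) \rangle$ and $G_{K_\q}$ onto $\langle \psi(x_\q), \psi(y_\q) \rangle$.
\end{proposition}

\begin{proof}
For each $v \in \Sigma$ choose a minimal presentation $\cG_v = F_v/N_v$ with $F_v$ free pro-$p$. The rank of $F_v$ is $\dim K_v^\ast/K_v^{\ast p}$. This is at most $2 + [K_v : \Q_p]$ if $v \mid p$, and at most $2$ otherwise. For $\q \in S$ we take the tame presentation
\[
\cG_\q = \langle s_\q, f_\q \mid f_\q s_\q f_\q^{-1} = s_\q^{N\q} \rangle,
\]
where $s_\q$ generates inertia.

As $N\q \equiv 1 \bmod p$, the group $\cG_\q$ has an $\FF_p$-valued character that is non-zero on $s_\q$. Lemma \ref{lCFT}$(a)$ therefore shows that the images of the $s_\q$ in the Frattini quotient of $\cG$ are linearly independent. So there is a minimal presentation $\cG = F/N$, where $F$ is free on the $x_\q$ and some further generators, and $x_\q$ maps to the image of $s_\q$. Lift each map $\cG_v \to \cG$ to a homomorphism $\iota_v: F_v \to F$, with $\iota_\q(s_\q) = x_\q$.

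We claim that $N$ is generated, as a closed normal subgroup, by the groups $\iota_v(N_v)$. If not, there is a non-zero $F$-invariant homomorphism $\lambda: N \to \FF_p$ that kills all of them. Its transgression in $H^2(\cG, \FF_p)$ is non-zero, because the presentation is minimal. The image of this class in $H^2(\cG_v, \FF_p)$ is the transgression of $\lambda \circ \iota_v = 0$. This contradicts Lemma \ref{lCFT}$(b)$.

Let $\pi: F \to F_S$ be the retraction that kills the further generators. Put $y_\q := \pi(\iota_\q(f_\q))$, and let the $w_l$ be the images under $\pi \circ \iota_v$ of the free generators of $F_v$, for all $v \in \Sigma_0$. Then $u \leq n + 2\#\Sigma_0$, which gives the stated bound.

If $\psi$ satisfies (\ref{eRelations}), then $\psi \circ \pi$ kills $\iota_\q(N_\q)$ for $\q \in S$ and the whole of $\iota_v(F_v)$ for $v \in \Sigma_0$. By the claim it factors through $\cG$. The resulting map $\varphi$ is trivial on $G_{K_v}$ for $v \in \Sigma_0$, so it is unramified outside $S$. It has the stated local images at $S$ by construction.
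\end{proof}

\section{Some group theory}
\label{sGroup}
We now solve the equations (\ref{eRelations}) with no information at all about the elements $y_\q$ and $w_l$. Write $F_{p, k}$ for the free pro-$p$ group on $x_1, \dots, x_k$.

The Magnus map $x_i \mapsto 1 + X_i$ sends $F_{p, k}$ to the units of the ring $\FF_p\langle\langle X_1, \dots, X_k \rangle\rangle$ of non-commutative power series. Let $\mu(y; i_1, \dots, i_s) \in \FF_p$ be the coefficient of $X_{i_1} \cdots X_{i_s}$ in the image of $y$.

Let $\psi$ be a homomorphism from $F_{p, k}$ to a finite $p$-group $P$. The augmentation ideal of $\FF_p[P]$ is nilpotent of dimension $\#P - 1$, so its $\#P$-th power is zero. Substituting $\psi(x_i) - 1$ for $X_i$ therefore gives the identity
\begin{align}
\label{eMagnus}
\psi(y) = 1 + \sum_{1 \leq s < \#P} \ \sum_{i_1, \dots, i_s \in [k]} \mu(y; i_1, \dots, i_s) \, (\psi(x_{i_1}) - 1) \cdots (\psi(x_{i_s}) - 1)
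\end{align}
in $\FF_p[P]$, for every $y \in F_{p, k}$.

We also use Ramsey's theorem \cite{Ramsey}: given $m$, $h$ and $c$, if $k$ is large enough and the $m$-element subsets of $[k]$ are colored with $c$ colors, then some $h$-element subset of $[k]$ has all its $m$-element subsets of the same color.

\begin{proposition}
\label{pBlocks}
Given integers $m \geq 2$, $d \geq 1$ and $u \geq 0$, there is an integer $R(m, d, u)$ with the following property. Let $k \geq R(m, d, u)$. For every prime $p \mid m$ let
\[
y_{p, 1}, \dots, y_{p, k}, \ w_{p, 1}, \dots, w_{p, u}
\]
be arbitrary elements of $F_{p, k}$. Then there are disjoint sets $B_1, \dots, B_d \subseteq [k]$, each of size $m$, for which the following holds.

Let $p \mid m$, let $P$ be a $p$-group of order dividing $m$, and let $h_1, \dots, h_d \in P$. Define $\psi: F_{p, k} \to P$ by $\psi(x_i) = h_j$ for $i \in B_j$, and $\psi(x_i) = 1$ for all other $i$. Then
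\[
\psi(y_{p, i}) \in \langle h_j \rangle \ \text{ for } j \in [d] \text{ and } i \in B_j, \qquad \psi(w_{p, l}) = 1 \ \text{ for } l \in [u].
\]
\end{proposition}

\begin{proof}
Color a subset $\{a_1 < \dots < a_m\}$ of $[k]$ by the list of all the values
\[
\mu(y_{p, a_{t_0}}; a_{t_1}, \dots, a_{t_s}), \qquad \mu(w_{p, l}; a_{t_1}, \dots, a_{t_s}),
\]
indexed by $p \mid m$, $1 \leq s < m$, $t_0, \dots, t_s \in [m]$ and $l \in [u]$. The number of colors is bounded in terms of $m$ and $u$. If $k$ is large in terms of $m$, $d$ and $u$, Ramsey's theorem gives a set $I'$ of size $(d + 1)m$ all of whose $m$-element subsets have the same color. Let $I$ consist of the $dm$ smallest elements of $I'$.

By the \emph{order type} of a tuple of integers we mean the record of which of $<$, $=$, $>$ holds between each pair of entries. A subset of $I$ with at most $m$ elements is an initial segment of an $m$-element subset of $I'$. Hence, for $s < m$ and $i_0, \dots, i_s \in I$,
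\begin{itemize}
\item $\mu(y_{p, i_0}; i_1, \dots, i_s)$ depends only on $p$ and the order type of $(i_0, i_1, \dots, i_s)$;
\item $\mu(w_{p, l}; i_1, \dots, i_s)$ depends only on $p$, $l$ and the order type of $(i_1, \dots, i_s)$.
\end{itemize}
Cut $I$ into $d$ blocks $B_1, \dots, B_d$ of $m$ consecutive elements each.

Let $\psi$ be as in the statement and fix $i_0 \in B_j$. We apply (\ref{eMagnus}) to $y_{p, i_0}$. Only tuples $(i_1, \dots, i_s)$ with entries in $I$ contribute. Call two such tuples equivalent if corresponding entries lie in the same block and the tuples have the same order type after $i_0$ is adjoined. The summand in (\ref{eMagnus}) is constant on each equivalence class.

Consider a class whose tuples have an entry in some block $B_b$ with $b \neq j$. Let $r$ be the number of distinct entries lying in $B_b$, so that $1 \leq r \leq s < \#P$. We may replace the set of these entries by any other $r$-element subset of $B_b$, using the increasing bijection between the two sets. This does not change the class, since $B_b$ is an interval of $I$ that does not contain $i_0$. The size of the class is therefore a multiple of
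\[
\binom{m}{r} = \frac{m}{r} \binom{m - 1}{r - 1}.
\]
Now $\#P$ is a power of $p$ that divides $m$ and exceeds $r$. So this binomial coefficient is divisible by $p$, and the class contributes zero to (\ref{eMagnus}).

Only the tuples with all entries in $B_j$ remain. Thus $\psi(y_{p, i_0})$ is a polynomial in $h_j$, and lies in the subalgebra $\FF_p[\langle h_j \rangle]$ of $\FF_p[P]$. An element of $P$ in this subalgebra belongs to $\langle h_j \rangle$.

For $w_{p, l}$ there is no distinguished index $i_0$, so the same argument applies to every class. Hence $\psi(w_{p, l}) = 1$.
\end{proof}

\section{Proofs of the main theorems}
\label{sProofs}

\subsection{Proof of Theorem \ref{tMain}}
We may assume that $S$ is finite, that $m := \#G \geq 2$, and that the $g_j$ are distinct, so that $d \leq m$. Write $G = \prod_p G_p$ as the product of its Sylow subgroups, and let $g_{j, p}$ be the component of $g_j$ in $G_p$. These components generate $G_p$. In particular every prime $p \mid m$ divides $e$.

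Enumerate $S = \{\q_1, \dots, \q_k\}$ and apply Proposition \ref{pPresentation} for each $p \mid m$. This gives elements $y_{p, i}$ and $w_{p, l}$ of $F_{p, k}$. After adding trivial elements we may assume that $l$ runs through $[u]$ for every $p$, where
\[
u := 7[K : \Q] + 2\max_{p \mid m} \dim \Cl(K)[p] + 2\#T.
\]
Take $R := \max_{d \leq m} R(m, d, u)$, and let $B_1, \dots, B_d$ be the blocks given by Proposition \ref{pBlocks}. Let $\psi_p: F_{p, k} \to G_p$ be the homomorphism attached to $h_j := g_{j, p}$.

We check (\ref{eRelations}). The elements $w_{p, l}$ are killed by $\psi_p$. If $i$ lies in no block, then $\psi_p(x_i) = 1$ and the relation at $\q_i$ is trivial. If $i \in B_j$, then $\psi_p(y_{p, i}) \in \langle g_{j, p} \rangle$ commutes with $\psi_p(x_i) = g_{j, p}$. Moreover $g_{j, p}^{N\q_i} = g_{j, p}$, because $N\q_i \equiv 1 \bmod e$. So the relation at $\q_i$ holds.

We obtain homomorphisms $\varphi_p: G_K \to G_p$. Their product $\varphi: G_K \to G$ is trivial on $G_{K_v}$ for $v \in T$ and for archimedean $v$, and it is ramified only at primes in the blocks. A subgroup of $G$ is the product of its projections to the groups $G_p$. Hence, for $i \in B_j$, both the inertia group and the decomposition group at $\q_i$ have image $\langle g_j \rangle$. In particular $\varphi$ is surjective, and the fixed field $M$ of its kernel is as required. \qed

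\subsection{Proof of Theorem \ref{tQ}}
For part $(a)$, apply Theorem \ref{tMain} with $K = \Q$ to $R$ primes of $S$ that are $1$ modulo $e$. We get a surjection $\varphi: G_\Q \to G$, ramified at a set $S_1 \subseteq S$ of size at most $R$, whose inertia groups have order dividing $e$ and generate $G$.

For each $q \in S - S_1$ choose a prime $p \mid \#G$ with $q \equiv 1 \bmod p$. Note that $p \mid e$. Choose a character $\chi_q: G_\Q \to Z(G)$ of order $p$ and conductor $q$. Then
\begin{align}
\label{eTwist}
\varphi \cdot \prod_{q \in S - S_1} \chi_q
\end{align}
is a homomorphism. It agrees with $\varphi$ on the inertia groups at $S_1$, so it is surjective. It agrees with $\chi_q$ on the inertia groups at $q \in S - S_1$. This proves $(a)$.

We turn to $(b)$. Let $p \mid \#G$. By the Kronecker--Weber theorem and Burnside's basis theorem, the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S \cup \{\infty\}$ has $\#S$ generators. This gives the upper bound.

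For the lower bound it suffices to count surjections, since each field comes from $\#\mathrm{Aut}(G)$ of them. If $\#Z(G) \geq 3$, we may take for $\chi_q$ in (\ref{eTwist}) any of the $\#Z(G) - 1$ non-trivial homomorphisms $(\Z/q\Z)^\ast \to Z(G)$. This yields at least $2^{\#S - R}$ surjections.

Suppose now that $Z := Z(G)$ has order $2$. Then $G$ is a non-abelian $2$-group. Choose a normal subgroup $A \supseteq Z$ of order $4$. The conjugation action of $G$ on $A$ factors through a character $\varepsilon: G \to \FF_2$, because $4 \nmid \#\mathrm{Aut}(A)$. We first arrange that $\varepsilon$ vanishes on many Frobenius elements.

Let $G' \subseteq G^3$ be generated by the elements $(g, 1, g)$ and $(1, g, g)$ for $g \in G$. It has the same exponent as $G$. Its three projections to $G$ are surjective, and their compositions with $\varepsilon$ sum to zero. After enlarging $R$, we apply Theorem \ref{tMain} to $G'$ and a set $S_1 \subseteq S$ of size $R$. For each $q \in S - S_1$, at least one of the three resulting quadratic characters vanishes on $\mathrm{Frob}_q$. Put $k := \#S - R$. We conclude that there is a surjection $\varphi: G_\Q \to G$, unramified outside $S_1$, such that $\varepsilon(\varphi(\mathrm{Frob}_q)) = 0$ for at least $k/3$ primes $q \in S - S_1$.

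Regard $A$ as a $G_\Q$-module through $\varphi$, and let $A^\ast$ be its Cartier dual. Let $\mathrm{Sel} \subseteq H^1(G_\Q, A)$ be defined by the local conditions
\[
\mathcal{L}_v :=
\begin{cases}
0 & \text{if } v \in S_1 \cup \{\infty\}, \\
H^1(G_{\Q_v}, A) & \text{if } v \in S - S_1, \\
H^1_{\mathrm{unr}}(G_{\Q_v}, A) & \text{otherwise.}
\end{cases}
\]
With $\mathrm{Sel}^\ast$ the dual Selmer group, the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} reads
\[
\frac{\#\mathrm{Sel}}{\#\mathrm{Sel}^\ast} = \frac{\#H^0(G_\Q, A)}{\#H^0(G_\Q, A^\ast)} \prod_v \frac{\#\mathcal{L}_v}{\#H^0(G_{\Q_v}, A)}.
\]
The factors at finite $v \notin S$ equal $1$. For $q \in S - S_1$, the local Euler characteristic formula and local duality show that the factor is $\#H^0(G_{\Q_q}, A^\ast)$. This equals $\#A^{\mathrm{Frob}_q}$, as $q$ is $1$ modulo the exponent of $A$. It is at least $2$ for every such $q$, and it is $4$ for at least $k/3$ of them. Therefore
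\[
\#\mathrm{Sel} \gg_G 2^{4\#S/3}.
\]

Choose a cocycle $c$ in each class of $\mathrm{Sel}$. The maps $c \cdot \varphi$ are distinct homomorphisms $G_\Q \to G$, unramified outside $S$. On each decomposition group at $S_1$ they are conjugate to $\varphi$. By Minkowski's theorem the inertia groups of $\varphi$ at $S_1$ generate $G/[G, G]$. So $c \cdot \varphi$ maps onto $G/[G, G]$, and hence onto $G$.

Finally, multiply $c \cdot \varphi$ by the $Z$-valued character whose conductor is the product of the primes of $S$ at which $c \cdot \varphi$ is unramified. The result is ramified exactly at $S$. It is still surjective, since the non-trivial inertia groups are unchanged. There are only $2^{\#S}$ characters of this form, so we obtain $\gg_G 2^{\#S/3}$ distinct surjections. \qed

\subsection{Unramified extensions}

\begin{proof}[Proof of Theorem \ref{tGenus}]
Let $S$ be the set of primes in the statement. The group $G^n$ is generated by elements of order dividing $e$. If $R$ is large enough, Theorem \ref{tMain} gives $G$-extensions $M_1, \dots, M_n$ of $K$ whose compositum has group $G^n$. They are unramified outside $S$ and split at infinity, and their ramification indices divide $e$.

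If every $M_i \cap L$ were larger than $K$, these fields would generate a subfield of $L$ of degree at least $2^n > n$ over $K$. So $M_i \cap L = K$ for some $i$, and then $\Gal(M_iL/L) \cong G$.

A prime $\q \in S$ is tamely ramified in $M_i$, and its ramification index there divides each of its ramification indices in $L$. By Abhyankar's lemma, $M_iL/L$ is unramified above $\q$. At all other places $M_i/K$ is already unramified.

For the last assertion, take $K = \Q$ and $e = p$. A prime $q \neq p$ that ramifies in a cyclic field of degree $p$ is totally ramified and congruent to $1$ modulo $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cDensity}]
Let $L$ be an $H$-field. Among the ramified primes not dividing $\#H$, let $D_1$ be the product of those with ramification index $p$, and let $D_2$ be the product of the others. The latter have ramification index at least $p + 1$. The formula for the tame part of the discriminant gives
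\[
D_1 D_2^{1 + \delta} \leq |\Delta(L/\Q)|^{a}, \qquad \delta := \frac{1}{p^2 - 1}.
\]
At a prime $q \mid D_1$, Frobenius acts on inertia by raising to the power $q$. In a nilpotent group the normalizer of a subgroup of order $p$ centralizes it, so $q \equiv 1 \bmod p$. By Theorem \ref{tGenus}, if $L$ has no unramified $G$-extension, then $\omega(D_1) < R$.

As in the proof of Theorem \ref{tQ}$(b)$, the Kronecker--Weber theorem shows that there are $\ll_H (\#H)^{\omega(D_1D_2)}$ fields with given $D_1$ and $D_2$. So the number of exceptional fields is
\[
\ll_{G, H} \sum_{D_2} (\#H)^{\omega(D_2)} \cdot \#\{D_1 \leq X^a D_2^{-1 - \delta} : \omega(D_1) < R\}.
\]
For $D_2^{1 + \delta} \leq X^{a/2}$, Landau's estimate bounds the cardinality by
\[
O\left(X^a D_2^{-1 - \delta} \frac{(\log \log X)^R}{\log X}\right),
\]
and the resulting sum over $D_2$ converges. By the trivial bound, the remaining $D_2$ contribute $O(X^{a - \eta})$ for some $\eta > 0$. The density statement follows, since there are $\gg X^a$ fields with group $H$ by Kl\"uners--Malle \cite{KM}.
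\end{proof}

\begin{proof}[Proof of Corollary \ref{cSubset}]
Let $\Phi$ be the free product of $r$ copies of $\Z/p\Z$, and let $\Phi_0$ be the kernel of the map $\Phi \to \Z/p\Z$ that is the identity on each factor. Then $\Phi_0$ is free of rank $(p - 1)(r - 1)$, so for large $r$ it surjects onto $G$. Let $N$ be the intersection of the $\Phi$-conjugates of the kernel of this surjection.

The group $\Phi_0/N$ embeds in $G^p$. Hence $\Phi/N$ is a finite $p$-group, generated by elements $g_1, \dots, g_r$ of order $p$ that lie outside $\Phi_0/N$. Apply Theorem \ref{tMain} over $\Q$ to these generators, and let $M$ be the resulting totally real field.

The fixed field $L$ of $\Phi_0/N$ is cyclic of degree $p$. Every inertia group meets $\Phi_0/N$ trivially, so $M/L$ is unramified. Finally, $\Gal(M/L) = \Phi_0/N$ surjects onto $G$.
\end{proof}

\section{Two negative results}
\label{sLimits}
Let $p$ be odd, and let $P_d$ be the free group of class two and exponent $p$ on $d$ generators. Its abelianization is $\FF_p^d$, its commutator subgroup is $\wedge^2 \FF_p^d$, and the commutator map is the wedge product.

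Over $\Q$, a set of $k$ primes congruent to $1$ modulo $p$ gives a pro-$p$ Galois group with $k$ generators and $k$ relations. Our first result shows that these numbers alone do not explain Theorem \ref{tMain}.

\begin{proposition}
\label{pGeneric}
For every $k \geq 1$ there is a pro-$p$ group with generator rank $k$ and at most $k$ relations that does not surject onto $P_4$.
\end{proposition}

\begin{proof}
Choose $k$ relations in $[F_{p, k}, F_{p, k}]$ whose classes in $\wedge^2 \FF_p^k$ are independent and uniformly distributed. A surjection $F_{p, k} \to P_4$ induces a surjection $f: \FF_p^k \to \FF_p^4$. It kills the relations only if $\wedge^2 f$ kills their classes, which has probability $p^{-6k}$. There are at most $p^{4k}$ maps $f$, so some choice of relations excludes all of them.
\end{proof}

The group $P_d$ is semiabelian, so it occurs over $\Q$ with $d$ well-chosen ramified primes \cite{KS}. If the primes are not well chosen, many more may be needed.

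\begin{proposition}
\label{pLower}
For $d \geq 2$ there is a set $S$ of $\lfloor d^2/2 \rfloor$ primes congruent to $1$ modulo $p$ such that no $P_d$-extension of $\Q$ is unramified outside $S$.
\end{proposition}

\begin{proof}
Put $k := \lfloor d^2/2 \rfloor$. Given primes $q_1, \dots, q_k \equiv 1 \bmod p$ and $\FF_p$-valued characters $\chi_j$ of conductor $q_j$, put $\ell_{ij} := \chi_j(q_i)$ for $i \neq j$.

We first show by induction that every array $(\ell_{ij})$ occurs. Suppose that $q_j$ and $\chi_j$ have been chosen for $j < t$. Over $\Q(\zeta_p)$, the field cut out by the $\chi_j$ is linearly disjoint from the field generated by the $q_j^{1/p}$, because $\Gal(\Q(\zeta_p)/\Q)$ acts on their Galois groups through different characters. By Chebotarev's theorem there is a new prime $\q$ of $\Q(\zeta_p)$ of degree one with any prescribed Frobenius in their compositum. Take $q_t := N\q$, and let $\chi_t$ be the $p$-th power residue symbol modulo $\q$. This prescribes all $\ell_{tj}$ and $\ell_{jt}$.

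Now let $\varphi: G_\Q \to P_d$ be a surjection unramified outside $\{q_1, \dots, q_k\}$. Its abelianization is $\sum_j \chi_j v_j$ for vectors $v_1, \dots, v_k$ that span $\FF_p^d$. The decomposition group at $q_i$ has abelian image, since $q_i \equiv 1 \bmod p$ and $P_d$ has exponent $p$. Therefore
\begin{align}
\label{eGood}
\sum_{j \neq i} \ell_{ij} v_j \in \FF_p v_i \quad \text{whenever } v_i \neq 0.
\end{align}

Choose $(\ell_{ij})$ uniformly at random. For a fixed spanning tuple, the conditions (\ref{eGood}) for different $i$ are independent. Each has probability $p^{-(d - 1)}$, because the $v_j$ with $j \neq i$ span $\FF_p^d/\FF_p v_i$. The expected number of spanning tuples satisfying (\ref{eGood}) is thus at most
\[
\sum_{t = 0}^k \binom{k}{t} p^{dt} p^{-(d - 1)t} = (p + 1)^k \leq \left(\tfrac{2}{3}\right)^{d^2} p^{d^2} < \tfrac{1}{2} p^{d^2} < \#\mathrm{GL}_d(\FF_p).
\]
Since $\mathrm{GL}_d(\FF_p)$ acts freely on the set of these tuples, the set is empty for some array $(\ell_{ij})$.
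\end{proof}

\begin{thebibliography}{99}
\bibitem{AB}
B. Alberts and A. Bucur.
Counting number fields using multiple Dirichlet series.
\textit{arXiv preprint}, 2602.23619.

\bibitem{AK}
B. Alberts and J. Klys.
The distribution of $H_8$-extensions of quadratic fields.
\textit{Int. Math. Res. Not.}, 2021.

\bibitem{ALWW}
B. Alberts, R.J. Lemke Oliver, J. Wang and M.M. Wood.
Inductive methods for counting number fields.
Preprint, 2025.

\bibitem{BE}
N. Boston and J.S. Ellenberg.
Random pro-$p$ groups, braid groups, and random tame Galois groups.
\textit{Groups Geom. Dyn.} 5:265-280, 2011.

\bibitem{Frohlich}
A. Fr\"ohlich.
On fields of class two.
\textit{Proc. London Math. Soc. (3)} 4:235-256, 1954.

\bibitem{GS}
E.S. Golod and I.R. Shafarevich.
On the class field tower (Russian).
\textit{Izv. Akad. Nauk SSSR Ser. Mat.} 28:261-272, 1964.

\bibitem{Hansen}
W. Hansen.
Counting quaternion extensions by multi-heights.
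\textit{arXiv preprint}, 2610.18815.

\bibitem{Harbater}
D. Harbater.
Galois groups with prescribed ramification.
\textit{Contemp. Math.} 174:35-60, 1994.

\bibitem{KS}
H. Kisilevsky and J. Sonn.
On the minimal ramification problem for $\ell$-groups.
\textit{Compositio Math.} 146:599-606, 2010.

\bibitem{KM}
J. Kl\"uners and G. Malle.
Counting nilpotent Galois extensions.
\textit{J. Reine Angew. Math.} 572:1-26, 2004.

\bibitem{Koch}
H. Koch.
\textit{Galois theory of $p$-extensions}.
Springer, Berlin, 2002.

\bibitem{KP}
P. Koymans and C. Pagano.
On Malle's conjecture for nilpotent groups, I.
\textit{arXiv preprint}, 2103.17223.

\bibitem{LS}
D. Loughran and T. Santens.
The leading constant in Malle's conjecture.
\textit{arXiv preprint}, 2606.04983.

\bibitem{Malle1}
G. Malle.
On the distribution of Galois groups.
\textit{J. Number Theory} 92:315-329, 2002.

\bibitem{Malle2}
G. Malle.
On the distribution of Galois groups. II.
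\textit{Experiment. Math.} 13:129-135, 2004.

\bibitem{Morishita}
M. Morishita.
On certain analogies between knots and primes.
\textit{J. Reine Angew. Math.} 550:141-167, 2002.

\bibitem{NSW}
J. Neukirch, A. Schmidt and K. Wingberg.
\textit{Cohomology of number fields}, second edition.
Springer, Berlin, 2008.

\bibitem{Ramsey}
F.P. Ramsey.
On a problem of formal logic.
\textit{Proc. London Math. Soc. (2)} 30:264-286, 1930.

\bibitem{RR}
L. R\'edei and H. Reichardt.
Die Anzahl der durch $4$ teilbaren Invarianten der Klassengruppe eines beliebigen quadratischen Zahlk\"orpers.
\textit{J. Reine Angew. Math.} 170:69-74, 1934.

\bibitem{Reichardt}
H. Reichardt.
Konstruktion von Zahlk\"orpern mit gegebener Galoisgruppe von Primzahlpotenzordnung.
\textit{J. Reine Angew. Math.} 177:1-5, 1937.

\bibitem{RZ}
P. Roquette and H. Zassenhaus.
A class rank estimate for algebraic number fields.
\textit{J. London Math. Soc.} 44:31-38, 1969.

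\bibitem{Scholz}
A. Scholz.
Konstruktion algebraischer Zahlk\"orper mit beliebiger Gruppe von Primzahlpotenzordnung I.
\textit{Math. Z.} 42:161-188, 1937.

\bibitem{Shafarevich}
I.R. Shafarevich.
On the construction of fields with a given Galois group of order $l^\alpha$ (Russian).
\textit{Izv. Akad. Nauk SSSR Ser. Mat.} 18:261-296, 1954.

\bibitem{SV}
A. Shankar and I. Varma.
Malle's conjecture for Galois octic fields over $\Q$.
Preprint, 2025.

\bibitem{Smith}
A. Smith.
$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture.
\textit{arXiv preprint}, 1702.02325.

\bibitem{Wood}
M.M. Wood.
Nonabelian Cohen--Lenstra moments.
\textit{Duke Math. J.} 168:377-427, 2019.

\bibitem{Zelmanov}
E. Zelmanov.
On groups satisfying the Golod--Shafarevich condition.
In \textit{New horizons in pro-$p$ groups}, Progr. Math. 184, Birkh\"auser, 2000, 223-232.
\end{thebibliography}
\end{document}
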